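# Sum-of-Squares Lower Bounds for the Cap Set Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ellenberg and Gijswijt showed that a subset of $\mathbb F_3^n$ with no three points on a line has $O(2.756^n)$ elements. We prove that Sum-of-Squares needs degree exponential in $n$ to certify any bound $c^n$ with $c<3$. More precisely, with $N=3^n$, the degree $2d$ relaxation has value at least $N\exp(-O(\sqrt{\log N\cdot\log(d\log N)}))$. The same holds for every translation-invariant equation in three variables over a fixed finite field.

## 1 Introduction

The Sum-of-Squares (SoS) hierarchy [Las01, Par00] assigns to a combinatorial maximization problem a decreasing sequence of upper bounds, indexed by a degree. Its low levels contain much of the analytic toolkit of extremal combinatorics, including eigenvalue bounds, the Lovász theta function, and many Cauchy–Schwarz arguments. A degree lower bound for an extremal theorem therefore excludes a large family of proofs at once.

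This paper concerns the cap set theorem [CLP17, EG17]. Its proof is a rank computation over $\mathbb F_3$, and Fourier analysis has never produced a comparable bound. To our knowledge, it was open whether SoS could prove an exponential saving even at constant degree.

### 1.1 Our contributions

Fix a prime power $q$ and nonzero $\alpha,\beta,\gamma\in\mathbb F_q$ with $\alpha+\beta+\gamma=0$. Let $G=\mathbb F_q^n$ and $N=q^n$. A *triple* is a set of three distinct points that, in some order, satisfy $\alpha a+\beta b+\gamma c=0$. A set is *free* if it contains no triple. The coefficients $(1,-2,1)$ give progression-free sets, which for $q=3$ are the cap sets. The largest free set is the optimum of

$$\max \sum_{a\in G}x_a\qquad\text{subject to}\qquad x_a^2=x_a,\qquad x_ax_bx_c=0\ \text{ for every triple }\{a,b,c\}.\tag{1}$$

We answer the following question.

> *At what degree does SoS prove that the optimum of (1) is at most $N^{1-\varepsilon}$?*

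**Theorem 1.1.** There is a constant $C=C(q)$ such that, for all $n,d\ge1$, program (1) has a degree $2d$ pseudo-expectation with
$$\tilde{\mathbb E}[x_a]\ \ge\ \exp\Big(-C\sqrt{\log N\cdot\log(d\log N)}\Big)\qquad\text{for every }a\in G.$$

Thus the relaxation has value $N^{1-o(1)}$ at every degree $N^{o(1)}$. This determines the required degree up to the constant in the exponent.

**Corollary 1.2.** For every sufficiently small fixed $\varepsilon>0$ and all large $n$, the least degree at which SoS proves the bound $N^{1-\varepsilon}$ lies between $N^{\Omega(\varepsilon^2)}$ and $N^{O(\varepsilon)}$.

Certificates of unrestricted degree must have size doubly exponential in $n$.

**Corollary 1.3.** Fix $\varepsilon\in(0,1)$ and let $n$ be large. If $N^{1-\varepsilon}-\sum_a x_a=\sum_iP_i^2$ on all free sets, then the polynomials $P_i$ together contain at least $2^{N^{\Omega(\varepsilon^2)}}$ monomials.

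**Remark 1.4.** The substitution $a\mapsto(\alpha a,\beta a,\gamma a)$ transfers Theorem 1.1 to tri-colored sum-free sets [BCC+17]. Taking $q=4$ covers those in $\mathbb F_2^{2n}$.

### 1.2 Relation to prior work on cap sets

Fourier analysis bounds the density of a cap set by $O(1/n)$ [Mes95] and, with much more work, by $n^{-1-c}$ [BK12]. The method of Kelley and Meka [KM23] gives $\exp(-n^{c})$, and Raghavan [Rag26] sharpened this to $\exp(-\Omega(n^{1/5}))$. These arguments have counterparts in the integers, where Behrend's sets of density $\exp(-O(\sqrt{\log N}))$ [Beh46] rule out a power saving.

The polynomial method [CLP17, EG17] shows that $\mathbb F_3^n$ has no such sets. Theorem 1.1 says that low-degree SoS cannot tell that they are missing. This is a statement about SoS, and we do not claim that SoS captures every analytic argument. Limits of the polynomial method itself are studied in [KL26].

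Spectral and semidefinite bounds for independent sets in hypergraphs were developed in [BGP17, FGL19, COSV22]. Filmus, Golubev and Lifshitz [FGL19] list progression-free sets among the problems that have this form. Rué and Spiegel [RS23] developed flag algebras for vector spaces over finite fields. We know of no earlier superconstant degree lower bound for certifying a power saving in (1).

### 1.3 An overview of the proof

**The candidate.** Put each point $v$ into a random set with probability $p(v)\approx\delta$. Inclusion–exclusion writes the probability that this set contains $S$ and is free as a signed sum over families of triples. We keep only the families that can be built from $S$ by repeatedly completing a pair to a triple. We then average over slightly nonconstant functions $p$.

**Finding a square.** To analyze $\tilde{\mathbb E}[x_Sx_{S'}]$, we grow one region from $S$ and another from $S'$, and stop each at the points reached by the other. This rule is circular and can have several solutions. An alternating sum over chains of solutions gives an exact decomposition into left, middle and right parts. The leading term is a sum of squares.

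**Handling the middle terms.** Consider a middle part with $k$ points of its own that touches $j$ points of the two sides. We bound it in two ways, losing a factor $K=\Theta(d\log N)$ to a constant power per point in each.

- A Fourier estimate, which uses the randomness of $p$, gains $\delta^{k/2}$.
- A counting estimate gains $\delta^{(k+j)/2}$ but loses $N^k$.

One of the two always suffices once $\log^2(1/\delta)$ exceeds a large multiple of $\log N\log K$. This is where the Behrend shape comes from.

### 1.4 Comparison to other Sum-of-Squares lower bounds

The lower bounds of [Gri01, Sch08, HL22] concern sparse systems of parity constraints and rely on expansion. Program (1) has order $N^2$ constraints on $N$ variables and contains many small dense subsystems.

The plan of splitting terms into left, middle and right parts, extracting a square, and charging the other terms and the truncation error to it is due to Barak et al. [BHK+16]. Potechin and Rajendran [PR20] put it in general form. We use this plan but not their theorems, which need a random input.

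Our candidate is a restriction of the Mayer expansion of the hard-core gas [SS05], similar in spirit to the connected truncation of [JPR+21]. The circular stopping rule resembles the alternating fixed point of logic programming [VG93].

### 1.5 Organization of the paper

Section 2 contains preliminaries, and Section 3 defines the pseudo-expectation. Section 4 proves the decomposition. Sections 5, 6 and 7 estimate the leading term, the middle terms and the truncation error. Section 8 combines these estimates.

## 2 Preliminaries

### 2.1 The Sum-of-Squares hierarchy

**Definition 2.1.** A *degree $2d$ pseudo-expectation* for (1) is a linear functional $\tilde{\mathbb E}$ on real polynomials of degree at most $2d$ such that:

1. $\tilde{\mathbb E}[1]=1$;
2. $\tilde{\mathbb E}$ vanishes on multiples of $x_a^2-x_a$ and of the monomials of triples;
3. $\tilde{\mathbb E}[P^2]\ge0$ whenever $\deg P\le d$.

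The *value* of the relaxation is the maximum of $\tilde{\mathbb E}[\sum_ax_a]$. SoS proves a bound at degree $2d$ if the value does not exceed that bound.

Write $x_S=\prod_{a\in S}x_a$. A pseudo-expectation is determined by the numbers $\tilde{\mathbb E}[x_S]$. Given condition 2, it suffices to check condition 3 for $P=\sum_SP_Sx_S$, where $S$ ranges over free sets of size at most $d$. We write $\|P\|_1=\sum_S|P_S|$.

### 2.2 Parameters and notation

Set
$$K=\lceil 3d\log N\rceil,\qquad \Delta=\Big\lceil\sqrt{\log N/\log K}\,\Big\rceil,\qquad \delta=K^{-C_0\Delta},$$
where $C_0=C_0(q)$ is a large constant. Until Section 8.2, constants hidden in $O(\cdot)$ depend only on $q$ and never on $C_0$. We also assume until then that $\delta>1/N$. For large $C_0$ this forces $N$ and $K$ to be large.

Let $\mathcal T[V]$ be the set of triples contained in $V$. Each point of a triple is a linear combination of the other two, and two points lie in at most six triples. Fix a nontrivial additive character $\chi$ of $\mathbb F_q$. For tuples $\eta,w\in G^m$, put $\eta\cdot w=\sum_i\eta_i\cdot w_i$.

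### 2.3 Two elementary lemmas

**Lemma 2.2.** Let $g$ be a univariate polynomial of degree at most $K$, and let $\theta$ be uniform on $[0,K^{-4}]$. Then
$$|g(0)|^2+|g'(0)|^2\le K^{O(1)}\,\mathbb E|g(\theta)|^2,\qquad |g(-1)|^2\le K^{O(K)}\,\mathbb E|g(\theta)|^2.$$

*Proof.* Rescale to $[-1,1]$, expand in Legendre polynomials, and apply Cauchy–Schwarz. The $m$-th Legendre polynomial has mean square $1/(2m+1)$. At the endpoints it has modulus $1$ and its derivative has modulus $m(m+1)/2$. For $|z|\ge1$ it has modulus at most $(2|z|)^m$. ∎

**Lemma 2.3.** Consider $e$ equations on $G^m$ of the form $\sum_i\lambda_iz_i=b$, with $\lambda_i\in\mathbb F_q$ and $b\in G$. Suppose $h:G^m\to[-1,1]$ depends only on which of them hold. Then $h$ is a linear combination of indicators of systems of at most $m$ of the equations, with coefficients of total absolute value at most $(2e+1)^m$.

*Proof.* We induct on $m$, the case $m=0$ being trivial. Let $H_1,H_2,\dots$ be the solution sets of the equations with nonzero left side. Let $h_0$ be the value of $h$ outside their union, or $0$ if they cover $G^m$. Then
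$$h=h_0+\sum_i\mathbf 1_{H_i}h_i,\qquad h_i=(h-h_0)\prod_{l<i}(1-\mathbf 1_{H_l}).$$
Each $H_i$ is parametrized by $G^{m-1}$, and the induction hypothesis applies to $h_i/2$ on it. ∎

## 3 Definitions and Main Theorem Statement

### 3.1 Growing a set along triples

**Definition 3.1.** Let $\mathcal F$ be a family of triples and let $S,W\subseteq G$. Define $\rho_{\mathcal F}(S;W)$ to be the smallest set $U\supseteq S$ that contains every triple of $\mathcal F$ having two points in $U\setminus W$.

Points of $W$ can be reached, but they cannot be used to reach other points. The set $\rho_{\mathcal F}(S;W)$ is increasing in $S$ and decreasing in $W$, and
$$S\subseteq S_1\subseteq\rho_{\mathcal F}(S;W)\quad\Longrightarrow\quad\rho_{\mathcal F}(S_1;W)=\rho_{\mathcal F}(S;W).\tag{2}$$
We will use the following description, which is immediate from the definition.

**Fact 3.2.** We have $\rho_{\mathcal F}(S;W)=U$ if and only if $\rho_{\mathcal F\cap\mathcal T[U]}(S;W\cap U)=U$ and no triple of $\mathcal F$ has two points in $U\setminus W$ and one outside $U$.

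We say that $S$ *generates* $V\supseteq S$ if $\rho_{\mathcal T[V]}(S;\emptyset)=V$. Each new point completes a pair of earlier points. Hence $S$ generates at most $(3v^2)^v$ sets of size $v$. Here and below, $0^0=1$.

**Lemma 3.3.** Let $\mathcal T_0$ be a family of triples. Take finitely many sets $S_i\subseteq U_i$ and $W_i$, and put $m=\sum_i|U_i\setminus S_i|$. Then
$$\Big|\sum_{\mathcal F\subseteq\mathcal T_0}(-1)^{|\mathcal F|}\prod_i\mathbf 1[\rho_{\mathcal F}(S_i;W_i)=U_i]\Big|\le(2m)^m.$$

*Proof.* Compute each $\rho_{\mathcal F}(S_i;W_i)$ in rounds, adding all available points in each round. Fix the round in which each of the $m$ new points appears. There are at most $m^m$ choices.

Given these rounds, the conditions say that $\mathcal F$ avoids one prescribed family of triples and meets each of $m$ others. Inclusion–exclusion gives $2^m$ terms, each of which only asks $\mathcal F$ to avoid a prescribed family. The sum of $(-1)^{|\mathcal F|}$ under such a condition is $0$ or $1$. ∎

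**Definition 3.4.** For disjoint $L,M\subseteq G$, let
$$\Lambda_S(L,M)=\sum_{\mathcal F\subseteq\mathcal T[L\cup M]}(-1)^{|\mathcal F|}\,\mathbf 1[\rho_{\mathcal F}(S;M)=L\cup M].$$
Set $\Lambda_S(L,M)=0$ if $L$ and $M$ intersect.

**Lemma 3.5.** Let $v=|L\cup M|$.

1. We have $|\Lambda_S(L,M)|\le(2v)^v$, and $\Lambda_S(L,M)=0$ unless $S$ generates $L\cup M$.
2. If $S$ or $M$ contains a triple, then $\Lambda_S(L,M)=0$.
3. If $S$ is free, then $\Lambda_S(\emptyset,M)=\mathbf 1[S=M]$.

*Proof.* The first item follows from Lemma 3.3. For the second, adding or removing a triple inside $S$ or inside $M$ changes the sign and leaves $\rho_{\mathcal F}(S;M)$ unchanged. For the third, $\rho_{\mathcal F}(S;M)=S$ whenever $S\subseteq M$. ∎

### 3.2 The random intensity

**Definition 3.6.** A *random program of length $J$* starts from $\xi_0=0\in G$. For $i=1,\dots,J$ it makes the following independent uniform choices:

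- an *instruction*, consisting of $\lambda_1,\lambda_2,\lambda_3\in\mathbb F_q$ and $i',i''\in\{0,\dots,i-1\}$;
- a vector $\zeta_i\in G$, a value $h_i\in\mathbb F_q$, and an amplitude $\theta_i\in[0,K^{-4}]$.

It sets $\xi_i=\lambda_1\xi_{i'}+\lambda_2\xi_{i''}+\lambda_3\zeta_i$. Its *intensity* is $p=\delta f$, where
$$f(v)=1+\sum_{i=1}^J\theta_i\,\mathbf 1[\xi_i\cdot v=h_i].$$

Write $\mathbb E_J$ for the expectation over programs of length $J$. Write $\mathbb E$ for the expectation when $J\in\{0,\dots,K^2\}$ is itself random, with probability proportional to $2^{-J}$.

Put $p^V=\prod_{v\in V}p(v)$. For programs of length at most $2K^2$ and $|V|\le3K$, we have
$$\delta^{|V|}\le p^V\le2\delta^{|V|}.\tag{3}$$

### 3.3 The pseudo-expectation

For $|S|\le2d$ define
$$\tilde{\mathbb E}[x_S]=\mathbb E\sum_{|V|\le K}\Lambda_S(V,\emptyset)\,p^V,\tag{4}$$
and extend by linearity and the rule $x_a^2=x_a$.

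**Theorem 3.7.** If $C_0$ is large enough, then (4) is a degree $2d$ pseudo-expectation, and $\tilde{\mathbb E}[x_a]\ge\delta$ for all $a$.

A set with at most one point generates only itself. So $\tilde{\mathbb E}[1]=1$ and $\tilde{\mathbb E}[x_a]=\mathbb E\,p(a)\ge\delta$. By Lemma 3.5, $\tilde{\mathbb E}[x_S]=0$ unless $S$ is free. It remains to prove positivity.

From now on, fix $P=\sum_SP_Sx_S$ as in Section 2.1. For $M\subseteq G$, define a multilinear polynomial in the variables $p(v)$ by
$$u_M=\sum_{L:\ |L|+|M|\le K}u_M[L]\,p^L,\qquad u_M[L]=\sum_SP_S\Lambda_S(L,M).$$
The coefficient $u_M[L]$ is taken to be $0$ when $|L|+|M|>K$. Note that $u_M$ does not involve the variables indexed by $M$. For a set or tuple $X$, let $\partial_X$ be the corresponding partial derivative. Put
$$\mathcal N_t=\mathbb E\sum_M\sum_{|X|=t}\delta^{|M|+t}(\partial_Xu_M)^2,\qquad \|u\|^2=\max_{t\ge0}K^{-t}\mathcal N_t,$$
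where $X$ ranges over sets. We will show that $\tilde{\mathbb E}[P^2]\ge0.9\,\mathcal N_0$.

## 4 Decomposition into Left, Middle, and Right Parts

### 4.1 Middle kernels

A *kernel* is a real function $\kappa(L,R;M,A,A',Y)$. Here $L,R\subseteq G$ are arbitrary, while $M,A,A',Y$ are pairwise disjoint and $|M\cup A|,|M\cup A'|,|Y|\le K$. We always write
$$D=M\cup A\cup A',\qquad k=|A|+|A'|+|Y|.$$

**Definition 4.1.** A kernel is *admissible* if it has the following four properties.

- **(Size)** $|\kappa|\le K^{O(k)}$, and $\kappa(\emptyset,\emptyset;M,\emptyset,\emptyset,\emptyset)=1$.
- **(Invariance)** The value of $\kappa$ is unchanged when we apply an injection $D\cup L\cup R\cup Y\to G$ that fixes $D$ pointwise and preserves triples and non-triples.
- **(Locality)** Let $Z=L\cup D\cup Y$. A point of $R\setminus Z$ that forms no triple with two points of $Z$ can be deleted from $R$ without changing $\kappa$. The same holds with $L$ and $R$ exchanged.
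- **(Rigidity)** If $\kappa\ne0$, then:
  1. $L\cup M\cup A$ generates a subset of $L\cup D\cup Y$ that contains $A'$;
  2. $R\cup M\cup A'$ generates a subset of $R\cup D\cup Y$ that contains $A$;
  3. $L\cup R\cup D$ generates $L\cup R\cup D\cup Y$.

### 4.2 Decomposing a product

**Lemma 4.2.** There is an admissible kernel $\kappa$, vanishing unless its six arguments are pairwise disjoint, such that for all $S,S'$ and all $|V|\le K$,
$$\Lambda_{S\cup S'}(V,\emptyset)=\sum_{V=L\sqcup R\sqcup M\sqcup A\sqcup A'\sqcup Y}\Lambda_S(L,M\cup A)\ \kappa(L,R;M,A,A',Y)\ \Lambda_{S'}(R,M\cup A').$$

*Proof.* We may assume $S,S'\subseteq V$, since otherwise both sides vanish. Fix $\mathcal F\subseteq\mathcal T[V]$ and write $\rho=\rho_{\mathcal F}$.

**Stable pairs.** Call $(U,U')$ *stable* if
$$U=\rho(S;U')\qquad\text{and}\qquad U'=\rho(S';U).$$
Stable pairs correspond to the fixed points of $U\mapsto\rho(S;\rho(S';U))$. This map is increasing, so it has a least fixed point.

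A *chain* is a sequence of stable pairs $(U_i,U_i')_{i=0}^\ell$ with $\ell\ge0$ and $U_0\subsetneq\dots\subsetneq U_\ell$. The two members of a stable pair determine each other, so also $U_0'\supsetneq\dots\supsetneq U_\ell'$. Adding or removing the least stable pair matches up all chains except the one consisting of that pair alone. Therefore
$$\sum_{\text{chains}}(-1)^\ell=1.\tag{5}$$
Insert (5) into the definition of $\Lambda_{S\cup S'}(V,\emptyset)$. We fix the sets $U_i,U_i'$ and sum over $\mathcal F$ first.

**The partition.** Define
$$L=U_0\setminus U_0',\qquad R=U'_\ell\setminus U_\ell,\qquad M=U_0\cap U'_\ell,$$
$$A=U_0\setminus(L\cup M),\qquad A'=U'_\ell\setminus(R\cup M),\qquad Y=V\setminus(U_0\cup U'_\ell).$$
These six sets partition $V$. Given the partition, the nested sequences that produce it are exactly
$$U_i=L\cup M\cup A\cup Z_i,\qquad U_i'=R\cup M\cup A'\cup Z_i',$$
where
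$$\begin{aligned}&\emptyset=Z_0\subsetneq\dots\subsetneq Z_\ell,&&A'\subseteq Z_\ell\subseteq A'\cup Y,\\&\emptyset=Z'_\ell\subsetneq\dots\subsetneq Z'_0,&&A\subseteq Z'_0\subseteq A\cup Y.\end{aligned}\tag{6}$$

**The outer conditions.** Apply Fact 3.2 to the conditions $U_0=\rho(S;U_0')$ and $U'_\ell=\rho(S';U_\ell)$. They say three things:

- $\mathcal F\cap\mathcal T[U_0]$ is counted by $\Lambda_S(L,M\cup A)$.
- $\mathcal F\cap\mathcal T[U'_\ell]$ is counted by $\Lambda_{S'}(R,M\cup A')$.
- Every other triple of $\mathcal F$ is a *middle triple*. This means a triple in $V$ that is contained in neither $U_0$ nor $U'_\ell$ and has at most one point in each of $L$ and $R$.

**The middle conditions.** Assume the outer conditions. By monotonicity, (2) and induction, the remaining stability conditions together with $\rho(S\cup S';\emptyset)=V$ are equivalent to
$$\rho(U_{i-1};U_i')=U_i,\quad \rho(U_i';U_{i-1})=U'_{i-1}\quad(1\le i\le\ell),\qquad \rho(U_0\cup U'_\ell;\emptyset)=V.\tag{7}$$
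Only middle triples affect (7). In the first condition, a triple inside $U_0$ already lies in the starting set, and a triple inside $U'_\ell\subseteq U_i'$ cannot be used. The second condition is symmetric. In the third, both kinds of triple lie in the starting set.

The families $\mathcal T[U_0]$ and $\mathcal T[U'_\ell]$ intersect in $\mathcal T[M]$. If $M$ contains a triple, that triple affects none of the conditions. Then the sum over $\mathcal F$ vanishes, and so do both factors $\Lambda$. Otherwise the sum over $\mathcal F$ is a product of three sums. This proves the identity with
$$\kappa=\sum_{\ell\ge0}(-1)^\ell\sum_{(Z_i),(Z_i')\text{ as in (6)}}\ \ \sum_{\mathcal F\subseteq\{\text{middle triples}\}}(-1)^{|\mathcal F|}\,\mathbf 1[\mathcal F\text{ satisfies (7)}].$$
This formula does not involve $S$ or $S'$. We use it for all pairwise disjoint arguments and set $\kappa=0$ otherwise.

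**Admissibility.** There are at most $(k+1)^{2k+1}$ choices in (6), and the conditions (7) add at most $3k$ points in total. Lemma 3.3 gives $|\kappa|\le(k+1)^{2k+1}(6k)^{3k}$. If $V=M$, then $\ell=0$ and there are no middle triples, so $\kappa=1$. Invariance is clear. Locality holds because the point in question lies in no middle triple. The three parts of Rigidity follow from the three conditions in (7). ∎

### 4.3 Decomposing a derivative

**Lemma 4.3.** For every $W$ with $|W|\le K$, fix a subset $T(W)\subseteq W$. There is an admissible kernel $\kappa'$ such that, for all $S$ and all disjoint $W,L_1$ with $|W|+|L_1|\le K$,
$$\Lambda_S\big(L_1\cup T(W),\,W\setminus T(W)\big)=\sum_{W=M\sqcup A'}\ \sum_{L_1=L\sqcup Y}\Lambda_S(L,M)\,\kappa'(L,\emptyset;M,\emptyset,A',Y).$$
Moreover, $\kappa'$ vanishes unless $A=\emptyset$ and $L\cap(D\cup Y)=\emptyset$.

*Proof.* Let $V=L_1\cup W$. Classify the families $\mathcal F$ counted on the left by the set $U=\rho_{\mathcal F}(S;W)$. Put
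$$L=U\setminus W,\qquad M=U\cap W,\qquad A'=W\setminus M,\qquad Y=L_1\setminus L.$$
By Fact 3.2, this choice of $U$ means that $\mathcal F\cap\mathcal T[U]$ is counted by $\Lambda_S(L,M)$ and that every other triple of $\mathcal F$ has at most one point in $L$. By (2), the remaining condition is $\rho_{\mathcal F}(U;W\setminus T(W))=V$. It does not depend on the triples inside $U$. So we may take
$$\kappa'=\sum_{\mathcal F}(-1)^{|\mathcal F|}\,\mathbf 1[\rho_{\mathcal F}(U;W\setminus T(W))=V],$$
where $\mathcal F$ ranges over families of triples in $\mathcal T[V]\setminus\mathcal T[U]$ that have at most one point in $L$.

We use this formula, ignoring $R$, whenever $A=\emptyset$ and $L\cap(D\cup Y)=\emptyset$. Otherwise we set $\kappa'=0$. Size follows from Lemma 3.3. Invariance holds because $T(W)$ depends only on $D=W$. Locality holds as before. Rigidity holds because $U$ generates $V$ whenever $\kappa'\ne0$. ∎

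## 5 Bounds from the Leading Term

We first compare $\mathcal N_0$ crudely with the coefficients of $P$.

**Lemma 5.1.** We have $\mathcal N_0\ge K^{-O(K)}\|P\|_1^2$. Also, $\sum_M\delta^{|M|}u_M^2\le4\|P\|_1^2$ for every program of length at most $2K^2$.

*Proof.* With probability $\Omega(1)$ we have $J=1$, $\xi_1=0$ and $h_1=0$. Then $p$ is the constant $\delta(1+\theta_1)$, and $u_M$ is a polynomial of degree at most $K$ in $\theta_1$. By Lemma 3.5, its value at $\theta_1=-1$ is $P_M$. Lemma 2.2 gives
$$\mathcal N_0\ge K^{-O(K)}\delta^d\sum_MP_M^2\ge K^{-O(K)}\delta^d(N+1)^{-d}\|P\|_1^2.$$
Since $\delta^d(N+1)^{-d}\ge N^{-3d}\ge e^{-K}$, the first claim follows.

For the second claim, Lemma 3.5, the count of generated sets and (3) give
$$\sum_M\delta^{|M|/2}|u_M|\le\|P\|_1\sum_{v=0}^K\big(K^{O(1)}\sqrt\delta\big)^v\le2\|P\|_1.\qquad∎$$

The next lemma is the reason for using random programs. It says that $\mathcal N_0$ controls derivatives along any frequencies that are cheap to compute. The bound has no power of $N$ in it.

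**Lemma 5.2.** Fix a list of $s\le K^2$ instructions, each using its own fresh uniform vector. They may refer to one another's earlier outputs and to the frequencies $\xi_0,\dots,\xi_{K^2}$ of the random program, where $\xi_i$ is read as $0$ for $i>J$. Let $\eta\in G^m$ consist of the last $m$ outputs. Then, averaging also over the fresh vectors,
$$\mathbb E\sum_M\delta^{|M|}\Big|\sum_{w\in G^m}\chi(\eta\cdot w)\,\delta^m\partial_wu_M\Big|^2\le K^{O(s)}\mathcal N_0.$$

*Proof.* Assume $s\ge1$. Fix a program of length $J\le K^2$ and append the $s$ instructions. Once the fresh vectors and the new values $h_i$ are fixed, $u_M$ is a polynomial of degree at most $K$ in each of the $s$ new amplitudes. Differentiate it once in each of the last $m$ amplitudes and set all $s$ of them to zero. The result is
$$\sum_{w\in G^m}\ \prod_{i=1}^m\mathbf 1[\eta_i\cdot w_i=h_{J+s-m+i}]\ \delta^m\partial_wu_M,$$
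evaluated at the original intensity. By Lemma 2.2, applied one variable at a time, its square is at most $K^{O(s)}$ times the mean of $u_M^2$ over the new amplitudes.

The sum in the statement is a combination of $q^m$ such expressions with coefficients of modulus one. Also, a random program of length $J+s$ ends with our instructions with probability at least $K^{-O(s)}$. Hence the left side is at most
$$K^{O(s)}\sum_{J\le K^2}2^{-J}\,\mathbb E_{J+s}\sum_M\delta^{|M|}u_M^2\ \le\ K^{O(s)}\,2^s\big(2\mathcal N_0+4\cdot2^{-K^2}\|P\|_1^2\big).$$
Here we used the second part of Lemma 5.1 for lengths above $K^2$. By its first part, the right side is $K^{O(s)}\mathcal N_0$. ∎

## 6 Middle Term Bounds

A *test family* $g=(g_W)_{|W|\le K}$ is a family of bounded real functions of the program. We treat each $g_W$ as a constant polynomial. Thus $g_W[\emptyset]=g_W$, and its other coefficients and its derivatives vanish. Put $\|g\|^2=\mathbb E\sum_W\delta^{|W|}g_W^2$.

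Let $u'$ be either $u$ or a test family. For a kernel $\kappa$, define
$$\mathcal B_\kappa(u,u')=\mathbb E\sum_{L,R,M,A,A',Y}\kappa(L,R;M,A,A',Y)\ p^Dp^Yp^Lp^R\ u_{M\cup A}[L]\ u'_{M\cup A'}[R].$$

**Proposition 6.1.** If $\kappa$ is admissible, then
$$\Big|\mathcal B_\kappa(u,u')-\mathbb E\sum_Mp^Mu_Mu'_M\Big|\le\frac1{100}\|u\|\,\|u'\|.$$

To prove this, we expand the kernel according to the points of $L$ and $R$ that it touches. Suppressing the last four arguments, let
$$\hat\kappa(X,X')=\sum_{L\subseteq X,\ R\subseteq X'}(-1)^{|X\setminus L|+|X'\setminus R|}\kappa(L,R).$$
Then $\kappa(L,R)=\sum_{X\subseteq L,\,X'\subseteq R}\hat\kappa(X,X')$. Since $\sum_{L\supseteq X}u_W[L]p^L=p^X\partial_Xu_W$, we get
$$\mathcal B_\kappa(u,u')=\mathbb E\sum\hat\kappa(X,X')\ p^Dp^Yp^Xp^{X'}\ \partial_Xu_{M\cup A}\ \partial_{X'}u'_{M\cup A'}.\tag{8}$$

Put $j=|X|+|X'|$, so that $|\hat\kappa|\le K^{O(k+j)}$. Let $\mathcal B_{k,j}$ be the part of (8) with given $k$ and $j$. By Size,
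$$\mathcal B_{0,0}=\mathbb E\sum_Mp^Mu_Mu'_M.$$
In the next two lemmas, $k+j\ge1$. In their proofs we fix the sizes of all six sets, which costs a factor $K^{O(1)}$. In a nonzero term these sizes add up to at most $3K$.

### 6.1 The counting estimate

**Lemma 6.2.** $|\mathcal B_{k,j}|\le K^{O(k+j)}\,\delta^{(k+j)/2}N^k\,\|u\|\,\|u'\|$.

*Proof.* Put $F(W,X)=\delta^{(|W|+|X|)/2}|\partial_Xu_W|$, and define $F'$ from $u'$ in the same way. By (3), each term of (8) is at most
$$K^{O(k+j)}\delta^{(k+j)/2}\,F(M\cup A,X)\,F'(M\cup A',X').$$

Suppose $\hat\kappa(X,X')\ne0$. Every point of $X'$ must lie in $X\cup D\cup Y$ or form a triple with two points of that set. Otherwise Locality makes the sum defining $\hat\kappa$ cancel in pairs.

Now fix the index $(M\cup A,X)$. There are at most $N^k$ choices for $(A,A',Y)$, and then at most $K^{O(j)}$ choices for $X'$. So each index of $F$ occurs in at most $N^kK^{O(j)}$ nonzero terms. The same is true for $F'$. Apply Cauchy–Schwarz, using $\mathbb E\sum F^2\le\mathcal N_{|X|}\le K^j\|u\|^2$ and likewise $\mathbb E\sum F'^2\le K^j\|u'\|^2$. ∎

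### 6.2 The Fourier estimate

**Lemma 6.3.** $|\mathcal B_{k,j}|\le K^{O(k+j)}\,\delta^{k/2}\,\|u\|\,\|u'\|$.

*Proof.* List each of $M,A,A'$ in a fixed order of $G$. Replace the sums over $X,X',Y$ by sums over all tuples $w,w',y$ of the same lengths. To do so, divide $\hat\kappa$ by the appropriate factorials, and set it to zero if one of the tuples repeats an entry or if $y$ meets $D$. A configuration is now a vector $z$ of at most $3K$ points.

By an *equation* we mean a formal relation $z_i=z_{i'}$ or $\alpha z_i+\beta z_{i'}+\gamma z_{i''}=0$ between coordinates. There are $K^{O(1)}$ equations. For fixed $M,A,A'$, Invariance shows that the coefficient depends only on which equations hold.

**Step 1: reduction to one system of equations.** If $\hat\kappa(X,X')\ne0$, then $\kappa(L,R)\ne0$ for some $L\subseteq X$ and $R\subseteq X'$. By Rigidity, $z$ then satisfies a *witness*. This is a list of at most $3k$ equations that performs three computations, obtaining each new coordinate from at most two earlier ones:
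$$A'=\varphi(w),\qquad A=\varphi'(w'),\qquad y=\varphi''(w,w').\tag{9}$$
The maps are affine, and their linear parts depend only on the witness. The constant term of $\varphi$ depends only on $(M,A)$, and that of $\varphi'$ only on $(M,A')$. The constant term of $\varphi''$ may depend on all three sets.

There are $K^{O(k)}$ possible witnesses. Order them, and split the coefficient according to the first one that $z$ satisfies. Apply Lemma 2.3 to each piece, in the variables $(w,w',y)$, and multiply by the indicator of the witness. This writes the coefficient as
$$\sum_\Sigma c_\Sigma(M,A,A')\,\mathbf 1[z\text{ satisfies }\Sigma],\qquad|c_\Sigma|\le K^{O(k+j)}.$$
Here $\Sigma$ ranges over $K^{O(k+j)}$ lists of $O(k+j)$ equations, each containing a designated witness. It suffices to treat one $\Sigma$.

**Step 2: Fourier expansion.** We can write
$$f(v)=\sum_{i=0}^{K^2}\sum_{\lambda\in\mathbb F_q}b_{i,\lambda}\,\chi(\lambda\xi_i\cdot v),$$
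where the coefficients depend on the program and satisfy $|b_{i,\lambda}|\le1$. Expand $p=\delta f$ in this way at every coordinate of $w,w',y$. This gives $K^{O(k+j)}$ terms, and we fix one.

Write the equations of $\Sigma$ as $e(z)=0$. The indicator of $\Sigma$ equals the product of the three indicators of (9) and
$$\mathbb E_\zeta\,\chi\Big(\sum_{e\in\Sigma}\zeta_e\cdot e(z)\Big),$$
where the $\zeta_e\in G$ are independent and uniform. Summing over $y$ now amounts to substituting $y=\varphi''(w,w')$. The total phase becomes
$$\eta\cdot w+\eta'\cdot w'+(\text{a term independent of }w,w').$$

The frequencies $\eta,\eta'$ do not depend on $M,A,A'$. They can be computed from the $\zeta_e$ and $\xi_i$ with $O(k+j)$ instructions, as follows. First add up the frequencies attached to each coordinate of $w,w',y$. Then go through the computation of $y$ in reverse order. When a coordinate was computed as $\lambda z_i+\lambda'z_{i'}$, add $\lambda$ and $\lambda'$ times its frequency to the frequencies of $z_i$ and $z_{i'}$.

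**Step 3: separating the two sides.** Let $m$ be the length of $w$, and put
$$F=\delta^{|M\cup A|/2}\sum_w\mathbf 1[A'=\varphi(w)]\,\chi(\eta\cdot w)\,\delta^m\partial_wu_{M\cup A}.$$
Define $F'$ symmetrically. By (3), our term is at most
$$K^{O(k+j)}\delta^{k/2}\ \mathbb E\,\mathbb E_\zeta\sum_{M,A,A'}|F|\,|F'|.$$
Extend the sum over $A'$ to all tuples in $G^{|A'|}$. Parseval's identity gives
$$\sum_{A'}|F|^2\le\delta^{|M\cup A|}\ \mathbb E_{\zeta'}\Big|\sum_w\chi\big(\eta\cdot w+\zeta'\cdot\varphi(w)\big)\,\delta^m\partial_wu_{M\cup A}\Big|^2,$$
where $\zeta'$ is uniform in $G^{|A'|}$.

The constant term of $\varphi$ contributes a factor of modulus one. The resulting frequency of $w$ is computed by $O(k+j)$ instructions, by the same reverse pass as in Step 2. This number is below $K^2$. Each set $M\cup A$ arises from at most $K^k$ pairs $(M,A)$. Lemma 5.2 therefore yields
$$\mathbb E\,\mathbb E_\zeta\sum_{M,A,A'}|F|^2\le K^{O(k+j)}\mathcal N_0\le K^{O(k+j)}\|u\|^2.$$

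If $u'=u$, the same argument applies to $F'$. If $u'=g$ is a test family, then $w'$ is empty and $\sum_A|F'|^2\le\delta^{|M\cup A'|}g_{M\cup A'}^2$. This gives the bound $K^k\|g\|^2$. In both cases, Cauchy–Schwarz finishes the proof. ∎

### 6.3 Proof of Proposition 6.1

Let $k+j\ge1$, and recall that $\delta=K^{-C_0\Delta}$.

If $j\le\Delta k$, use Lemma 6.3. The factor in front of $\|u\|\,\|u'\|$ is at most $K^{O(\Delta k)-C_0\Delta k/2}$.

If $j>\Delta k$, use Lemma 6.2. Since $N^k\le K^{\Delta^2k}\le K^{\Delta j}$, the factor is at most $K^{O(\Delta j)-C_0\Delta j/2}$.

For large $C_0$, the factor is at most $K^{-(k+j)}$ in both cases. The sum of these bounds over $(k,j)\ne(0,0)$ is $O(1/K)\le1/100$. ∎

## 7 Bounding Truncation Error

Let $\mathcal B^{\le}_\kappa$ be the part of the sum defining $\mathcal B_\kappa$ in which $|L|+|R|+|D|+|Y|\le K$.

**Lemma 7.1.** For the kernels of Lemmas 4.2 and 4.3, and any test family $g$,
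$$|\mathcal B_\kappa(u,u)-\mathcal B^\le_\kappa(u,u)|\le\frac{\mathcal N_0}{100},\qquad|\mathcal B_{\kappa'}(u,g)-\mathcal B^\le_{\kappa'}(u,g)|\le\frac{\sqrt{\mathcal N_0}\,\|g\|}{100}.$$

*Proof.* Expand $u$ in terms of the coefficients $P_S$. In a nonzero term of the first difference, the six sets are disjoint. Their union $V$ has size $v$ with $K<v\le3K$. By Lemma 3.5 and Rigidity, $S\cup S'$ generates $V$.

For fixed $S,S',v$, there are thus at most $(3v^2)^v6^v$ terms. Each is at most $|P_SP_{S'}|K^{O(v)}\delta^v$. The first difference is therefore at most $K^{O(K)}\delta^K\|P\|_1^2$.

In the second difference, $R=\emptyset$ and $S$ generates $V$. We also have
$$\delta^v|g_D|\le\delta^{v/2}\Big(\sum_W\delta^{|W|}g_W^2\Big)^{1/2}.$$
The same count bounds this difference by $K^{O(K)}\delta^{K/2}\|P\|_1\|g\|$.

Finally, $\|P\|_1\le K^{O(K)}\sqrt{\mathcal N_0}$ by Lemma 5.1, and $\delta\le K^{-C_0}$. Both claims follow for large $C_0$. ∎

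## 8 Proof of the Main Theorem

### 8.1 Positivity

The middle terms have been bounded in terms of $\|u\|$, which involves derivatives of all orders. We now show that $\mathcal N_0$ controls all of them.

**Lemma 8.1.** $\|u\|\le3\sqrt{\mathcal N_0}$.

*Proof.* Fix $t\ge0$. For each $W$ with $t\le|W|\le K$, let $T(W)$ be a $t$-element subset $T\subseteq W$ that maximizes $\mathbb E(\partial_Tu_{W\setminus T})^2$. Let
$$g_W=\partial_{T(W)}u_{W\setminus T(W)},$$
evaluated at the intensity of the program. For $|W|<t$, put $T(W)=\emptyset$ and $g_W=0$. Grouping the terms of $\mathcal N_t$ by $W=M\cup X$ shows that $\mathcal N_t\le K^t\|g\|^2$.

Expand one of the two factors $g_W$ in $g_W^2$ by Lemma 4.3. This gives
$$\|g\|^2\le\mathbb E\sum_Wp^Wg_W^2=\mathcal B^\le_{\kappa'}(u,g).$$
By Lemma 7.1, Proposition 6.1 and (3), the right side is at most
$$\Big|\mathbb E\sum_Wp^Wu_Wg_W\Big|+\frac{2}{100}\|u\|\,\|g\|\le\Big(2\sqrt{\mathcal N_0}+\frac{\|u\|}{50}\Big)\|g\|.$$
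Hence $(K^{-t}\mathcal N_t)^{1/2}\le2\sqrt{\mathcal N_0}+\|u\|/50$. Take the maximum over $t$, which is finite, and rearrange. ∎

*Proof of Theorem 3.7.* By (4) and Lemma 4.2, $\tilde{\mathbb E}[P^2]=\mathcal B^\le_\kappa(u,u)$. Proposition 6.1 and Lemmas 7.1 and 8.1 give
$$\tilde{\mathbb E}[P^2]\ \ge\ \mathbb E\sum_Mp^Mu_M^2-\frac{\|u\|^2}{100}-\frac{\mathcal N_0}{100}\ \ge\ \Big(1-\frac9{100}-\frac1{100}\Big)\mathcal N_0\ \ge\ 0.\qquad∎$$

### 8.2 Proofs of the results in the introduction

*Proof of Theorem 1.1.* If $\delta>1/N$, apply Theorem 3.7. If $\delta\le1/N$, use the expectation over a uniformly random singleton. In both cases $\tilde{\mathbb E}[x_a]\ge\max(\delta,1/N)$.

When $K\le N$, we have $\log(1/\delta)\le2C_0\sqrt{\log N\log K}$. When $K>N$, we have $\log N\le\sqrt{\log N\log K}$. Since $\log K=O(\log(d\log N))$, the theorem follows. ∎

*Proof of Corollary 1.2.* If the degree $2d$ value is at most $N^{1-\varepsilon}$, then Theorem 1.1 gives $d\log N\ge N^{\varepsilon^2/C^2}$.

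For the upper bound we use the theorem of Ellenberg and Gijswijt [EG17]: there is $c=c(q)>0$ such that every free subset of $\mathbb F_q^m$ has at most $3q^{(1-c)m}$ points.

Let $d=q^m$, and let $H$ be a coset of an $m$-dimensional subspace. For $S\subseteq H$, put $\pi_S=x_S\prod_{a\in H\setminus S}(1-x_a)$. Any degree $2d$ pseudo-expectation satisfies $\tilde{\mathbb E}[\pi_S]=\tilde{\mathbb E}[\pi_S^2]\ge0$. These numbers sum to $1$ and vanish unless $S$ is free. Freeness is translation-invariant, so
$$\tilde{\mathbb E}\Big[\sum_{a\in H}x_a\Big]=\sum_{S\subseteq H}|S|\,\tilde{\mathbb E}[\pi_S]\le3q^{(1-c)m}.$$
Summing over cosets bounds the value by $3q^{-cm}N$. For $\varepsilon<c/2$, take $m=\lceil2\varepsilon n/c\rceil$. ∎

*Proof of Corollary 1.3.* By Theorem 1.1, for some $d=N^{\Omega(\varepsilon^2)}$ there is a degree $2d$ pseudo-expectation with $\tilde{\mathbb E}[x_a]>2N^{-\varepsilon}$ for all $a$. We may take the $P_i$ to be multilinear. Suppose they contain fewer than $2^d$ monomials.

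Choose $W\subseteq G$ uniformly at random and set $x_a=0$ outside $W$. With positive probability, $|W|\ge N/2$ and no monomial of degree above $d$ survives. For such a $W$, the polynomial $N^{1-\varepsilon}-\sum_{a\in W}x_a$ agrees on all free sets with a sum of squares of polynomials of degree at most $d$.

The monomials of free sets are linearly independent as functions on free sets. So $\tilde{\mathbb E}$ takes the same value on these two polynomials. But it is negative on the first and nonnegative on the second. ∎

## 9 Conclusion

SoS needs degree exponential in $n$ to prove any exponential saving for cap sets. Up to the constant in the exponent, it does no better than examining small subspaces exhaustively.

Several questions remain. Corollary 1.2 leaves a gap between the exponents $\varepsilon^2$ and $\varepsilon$. Theorem 1.1 says nothing about densities above the Behrend scale, so it does not decide whether SoS of degree polynomial in $n$ proves the Kelley–Meka bound. It would also be interesting to treat other consequences of the polynomial method, such as the bounds for $(\mathbb Z/4\mathbb Z)^n$ and for sunflower-free families.
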